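\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\Us}{\mathcal U}
\newcommand{\Fs}{\mathcal F}
\newcommand{\Ks}{\mathcal K}
\let\phi\varphi
\let\epsilon\varepsilon

\begin{document}

\title{Strong Flexibility of Nonzero Lyapunov Exponents on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

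\begin{abstract}
We prove the strong flexibility conjecture of Bochi, Katok and Rodriguez Hertz for nonzero spectra in dimension two. For every $\xi>0$, every isotopy class of every compact connected surface contains a $C^\infty$ area preserving Bernoulli diffeomorphism with Lyapunov exponents $\pm\xi$. On a closed surface these diffeomorphisms are uniformly dense among all area preserving homeomorphisms. We approximate a given map by a pseudo-Anosov homeomorphism with an equidistributed periodic orbit of marked points. A slow-down along this orbit then controls both the exponent and the distribution of the invariant area.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{K79}, A. Katok showed that every compact surface carries a $C^\infty$ area preserving Bernoulli diffeomorphism with nonzero Lyapunov exponents. D. Dolgopyat and Ya. Pesin \cite{DP} extended this to manifolds of higher dimension. Their examples are homotopic to the identity, and the values of the exponents are not prescribed. J. Bochi, A. Katok and F. Rodriguez Hertz proposed that both the isotopy class and the exponents can be chosen at will. Write $\Diff^\infty_m(M)$ for the group of $C^\infty$ diffeomorphisms preserving a smooth volume $m$.

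\begin{conjecture*}[Strong flexibility, {\cite[Conjecture 1.2]{BKR}}]
Let $M$ be a compact connected manifold of dimension $d\ge2$, possibly with boundary. Let $\xi_1\ge\dots\ge\xi_d$ be numbers with zero sum. Then every connected component of $\Diff_m^\infty(M)$ contains an ergodic diffeomorphism with Lyapunov exponents $\xi_1,\dots,\xi_d$.
\end{conjecture*}

On a surface the spectrum has the form $(\xi,-\xi)$, and the components are the mapping classes, which are periodic, reducible or pseudo-Anosov \cite{Th}. For Anosov classes on the torus, H. Hu, M. Jiang and Y. Jiang \cite{HJJ} obtained arbitrarily small exponents, and every exponent between zero and that of the linear automorphism is realized in \cite{BKR}. For pseudo-Anosov classes, M. Gerber and A. Katok \cite{GK} obtained smooth Bernoulli representatives by slowing down the trajectories near the singularities. D. Veconi \cite{V} developed the thermodynamic formalism of these models, and Ya. Pesin, S. Senti and F. Shahidi \cite{PSS} used a slow-down to obtain polynomial decay of correlations on any oriented surface. To our knowledge, no earlier result treats all mapping classes or prescribes an arbitrary positive exponent in a pseudo-Anosov class.

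A related question comes from the theorem of J. Oxtoby and S. Ulam \cite{OU}, by which ergodic maps are uniformly dense among area preserving homeomorphisms. Their ergodic maps are only continuous. It is natural to ask whether they can be taken smooth, although KAM theory rules out density in the $C^\infty$ topology.

Our main result, Theorem \ref{main}, answers both questions on surfaces. It proves the conjecture for $d=2$ and every $\xi>0$, with the Bernoulli property in place of ergodicity. The surface may be nonorientable or have boundary, and the class may reverse orientation. For closed surfaces it goes further than the conjecture: the connected component can be replaced by any nonempty $C^0$-open set of area preserving homeomorphisms. We do not treat $\xi=0$ or dimensions $d\ge3$.

Our starting point is the slow-down of \cite{K79,GK}, in the form studied in \cite{V}. The argument differs from these works in three respects.
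\begin{itemize}
\item There the slow-down serves to make the map smooth. Here we also use it to store area. A parameter determines how much of the invariant area lies near one periodic orbit, and the exponent tends continuously to zero as this parameter grows.
\item The pseudo-Anosov map is not given in advance. We build it relative to a periodic orbit that follows the prescribed map and is nearly equidistributed, in the spirit of P. Lax \cite{Lax}. The stored area is then nearly equidistributed too, so the change of coordinates that restores $m$ is uniformly small.
\item The classification theorem determines a pseudo-Anosov representative only up to isotopy, and says nothing about its uniform distance to the prescribed map. We control this distance by twisting many times along a fine grid of curves, which forces these curves to be closed geodesics of the invariant flat metric.
\end{itemize}
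Producing pseudo-Anosov maps by twisting goes back to W. Thurston \cite{Th} and R. Penner \cite{Pen}. Our use of Behrstock's inequality follows a standard pattern (see \cite{CLM}). The link between twisting and flat cylinders is due to K. Rafi \cite{Rafi}, and the use of a prime period to exclude reducing curves is familiar from the theory of braid types (see \cite{Boy}).

The paper is organized as follows. Section 2 collects background on surfaces and proves a uniform version of Moser's theorem. Section 3 constructs a one-parameter family of smooth models of a pseudo-Anosov map, and Section 4 states the main results. In Section 5 we study the dynamics near the singularities and estimate the exponent. Section 6 reviews the facts on annular projections that we need. Section 7 constructs the pseudo-Anosov approximations, and Section 8 proves the main theorem.

\section{Preliminaries}

Throughout, $M$ is a compact connected $C^\infty$ surface with a Riemannian distance $d$. An \emph{area} is a probability measure with a smooth positive density, and $m$ is a fixed area. For maps we write $d(f,g)=\sup_x d(f(x),g(x))$. Let $S$ be the closed surface obtained by collapsing each boundary circle of $M$ to a point, and let $\Sigma_0\subset S$ be the set of these points. If $M$ is closed, then $S=M$ and $\Sigma_0=\emptyset$.

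\begin{proposition}[see \cite{Mun,Ep,FM,Mos,Ban}]\label{standard}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item A homeomorphism between closed smooth surfaces is a uniform limit of diffeomorphisms isotopic to it.
\item Collapsing the boundary gives a bijection between the isotopy classes of diffeomorphisms of $M$ and those of homeomorphisms of the pair $(S,\Sigma_0)$.
\item Any area $\mu$ is carried to any area $\mu'$ by a diffeomorphism isotopic to the identity. It can be chosen to tend to the identity as $\mu\to\mu'$ in $C^\infty$. If $\mu-\mu'$ is compactly supported in a connected open subset of the interior, it can be chosen with support in that set.
\item Isotopic elements of $\Diff^\infty_m(M)$ lie in the same component of this group.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{moser}
Let $M$ be closed and $\epsilon>0$. There is a weak$^*$ neighborhood $\Us$ of $m$ such that every area $\mu\in\Us$ is carried to $m$ by a diffeomorphism $u$, isotopic to the identity, with $d(u,\id)<\epsilon$.
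\end{lemma}

\begin{proof}
Take a triangulation such that the open stars $U_i$ of the vertices of its barycentric subdivision have diameter less than $\epsilon/4$. Grouped by the dimension of the corresponding simplex, the stars form three families, each consisting of disjoint connected sets. Let $(\zeta_i)$ be a smooth partition of unity with $\zeta_i\not\equiv0$ compactly supported in $U_i$, and put $c_i=\int\zeta_i\,d\mu/\int\zeta_i\,dm$.

In the sum $\mu=\sum\zeta_i\mu$, replace the terms $\zeta_i\mu$ by $c_i\zeta_im$, one family at a time. All intermediate measures are areas. By Proposition \ref{standard}(c), each of the three steps is realized by a diffeomorphism supported in the stars of one family. Hence $\mu$ is carried to $\mu'=\sum c_i\zeta_im$ by a diffeomorphism that moves points by less than $3\epsilon/4$. As $\mu\to m$ in the weak$^*$ topology, $c_i\to1$, so $\mu'\to m$ in $C^\infty$. One more application of Proposition \ref{standard}(c) finishes the proof.
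\end{proof}

For $p\ge1$, let $C_p$ be the Euclidean cone of angle $p\pi$. It has polar coordinates $(r,\vartheta)$ with $\vartheta\in\R/p\pi\Z$, and local flat coordinates $(s_1,s_2)=\pm(r\cos\vartheta,r\sin\vartheta)$.

\begin{definition}
Let $\Sigma\subset S$ be a finite set of \emph{marked points}. A homeomorphism $\phi$ of $(S,\Sigma)$ is \emph{pseudo-Anosov relative to $\Sigma$}, with \emph{dilatation} $\lambda>1$, if there are a finite $\phi$-invariant set $\Sigma^*\supset\Sigma$ and an atlas of \emph{flat charts} on $S\setminus\Sigma^*$ such that:
\begin{enumerate}
\item the transition maps have the form $(s_1,s_2)\mapsto(\pm s_1+c_1,\pm s_2+c_2)$;
\item in these charts $\phi$ has the form $(s_1,s_2)\mapsto(\pm\lambda s_1+c_1,\pm\lambda^{-1}s_2+c_2)$;
\item each $x\in\Sigma^*$ has a neighborhood identified, compatibly with the flat charts, with a neighborhood of the vertex of some $C_p$, where $p\ge3$ unless $x\in\Sigma$.
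\end{enumerate}
The points of $\Sigma^*$ are the \emph{singularities}. The horizontal and vertical foliations are denoted by $\Fs^u$ and $\Fs^s$. We normalize the flat area of $S$ to be $1$.
\end{definition}

Once $\Sigma$ is fixed, a \emph{curve} is a simple closed curve in $S\setminus\Sigma$ that bounds neither a M\"obius band in $S\setminus\Sigma$ nor a disc with at most one marked point. Two curves \emph{cross} if they cannot be made disjoint by an isotopy in $S\setminus\Sigma$. A \emph{multicurve} is a family of disjoint, pairwise nonisotopic curves.

\begin{proposition}[see \cite{Th,FLP}, and \cite{Wu} for nonorientable surfaces]\label{NT}
Suppose $S\setminus\Sigma$ has negative Euler characteristic. Every homeomorphism of $(S,\Sigma)$ is isotopic relative to $\Sigma$ to one that has finite order, or preserves a nonempty multicurve, or is pseudo-Anosov relative to $\Sigma$. No iterate of a pseudo-Anosov homeomorphism fixes the isotopy class of a curve.
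\end{proposition}

We obtain the Bernoulli property from the following special case of a theorem of A. Katok and K. Burns.

\begin{proposition}[{see \cite[Theorem 4.1]{KB}}]\label{KB}
Let $f$ be a $C^2$ area preserving diffeomorphism of a closed surface, and let $U$ be a connected open invariant set. Suppose $Q$ is a continuous field of quadratic forms of signature $(1,1)$ on $U$ such that $Q(Df\,v)>Q(v)$ for all nonzero vectors $v$ based in $U$. Then $f|_U$ is Bernoulli.
\end{proposition}

\section{A family of smooth pseudo-Anosov models}\label{models}

Let $\phi$ be pseudo-Anosov relative to $\Sigma=P\sqcup\Sigma_0$, where $P$ is a single periodic orbit and $\phi(\Sigma_0)=\Sigma_0$. Put $L=\log\lambda$. On a cone $C_p$ we use the coordinate $I=r^2/2$, so that the flat area is $dI\,d\vartheta$. The vector field
\begin{equation}\label{V}
V=L\,(s_1\partial_{s_1}-s_2\partial_{s_2})=L\,(2I\cos2\vartheta\,\partial_I-\sin2\vartheta\,\partial_\vartheta)
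\end{equation}
is well defined and divergence free. Let $F_t$ be its flow.

Choose $I_0>0$ so small that the sets $\{I\le\lambda^4I_0\}$ around the singularities are disjoint conical neighborhoods. For $x\in\Sigma^*$ let $N_x=\{I<\lambda^2I_0\}$, and put $N=\bigcup_xN_x$. We also require $\area(N)\le1/2$. On $N_x$ we have $\phi=\rho_x\circ F_1$, where $\rho_x$ maps the cone at $x$ to the cone at $\phi(x)$ and has the form $(I,\vartheta)\mapsto(I,\pm\vartheta+j\pi)$ with $j\in\Z$.

Fix a smooth nonincreasing function $w\colon(0,\infty)\to[0,\infty)$ such that
\[
w(I)=\frac1{I\log^2I}\quad\text{for small }I,\qquad w(I)=0\quad\text{for }I\ge I_0/2 .
\]
This function is integrable. Choose $c'>0$ so that the measure $\nu=c'w\,dI\,d\vartheta$ on $\bigcup_{x\in P}N_x$ has mass $1$. Since $P$ is one orbit, $\nu(N_x)=1/|P|$ for each $x\in P$. Choose $c''>0$ so that $c''w\,dI\,d\vartheta$ has total mass $b\le1$ on the remaining sets $N_x$.

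Given a parameter $a>0$, put $c_x=ac'$ for $x\in P$ and $c_x=c''$ for the other singularities. The \emph{slow-down function} on the cone at $x$ is
\[
\Psi(I)=\frac1{1+c_xw(I)} .
\]
It is nondecreasing and takes values in $(0,1]$. Let $G_t$ be the flow of $\Psi V$. Along both flows $|\dot I|\le2LI$. Hence, for $0\le t\le1$, the homeomorphism $F_{-t}\circ G_t$ of the cone is the identity on $\{I\ge\lambda^2I_0/2\}$. We may therefore define a homeomorphism of $S$ by
\[
f_a=\phi\circ F_{-1}\circ G_1=\rho_x\circ G_1\quad\text{on }N_x,\qquad f_a=\phi\quad\text{on }S\setminus N .
\]
It is isotopic to $\phi$ relative to $\Sigma^*$, and $f_a(N_x)=\phi(N_x)$.

Let $q_a=1/\Psi$ on $N$ and $q_a=1$ elsewhere, and define the probability measure
\begin{equation}\label{mua}
\mu_a=\frac{q_a\cdot\area}{1+b+a}.\qquad\text{Then}\quad\|\mu_a-\nu\|\le\frac4a
\end{equation}
in the total variation norm.

We now specify a smooth structure. Away from $\Sigma^*$ we use the flat charts. Near a singularity $x$ put $J=1/\log(1/I)$. If $x\notin\Sigma_0$, we use the chart $z=\sqrt{2J}\,e^{2i\vartheta/p}$. If $x\in\Sigma_0$, we replace $x$ by a boundary circle $\{J=0\}$ and use $(J,\vartheta)$ as collar coordinates. The result is a compact smooth surface $\widehat S$, which does not depend on $a$ and is diffeomorphic to $M$.

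\begin{proposition}\label{smooth}
The map $f_a$ defines a $C^\infty$ diffeomorphism of $\widehat S$, and $\mu_a$ is an $f_a$-invariant area on $\widehat S$. Along $\{J=0\}$ the map $f_a$ is infinitely tangent to $\rho_x$.
\end{proposition}

\begin{proof}
The flow $G_t$ preserves $q_a\,dI\,d\vartheta$ because $q_a\Psi V=V$ is divergence free. The maps $\rho_x$ preserve this measure because $c_x$ is constant along orbits. If $y\notin N$, then $q_a=1$ at both $y$ and $\phi(y)$, since $\phi(N_x)\supset\{I<I_0\}$. So $\mu_a$ is invariant.

Near $J=0$ we have $I=e^{-1/J}$ and $w\,dI=dJ$. Therefore
\[
q_a\,dI\,d\vartheta=\big(c_x+J^{-2}e^{-1/J}\big)\,dJ\,d\vartheta,\qquad
\Psi V=\frac{L\,e^{-1/J}}{e^{-1/J}+c_xJ^2}\,\big(2J^2\cos2\vartheta\,\partial_J-\sin2\vartheta\,\partial_\vartheta\big).
\]
All derivatives of $\Psi V$ in $(J,\vartheta)$ decay faster than any power of $J$. The derivatives of the change of coordinates between $(J,\vartheta)$ and $z$ grow at most polynomially in $1/J$. Thus $\Psi V$ is smooth and vanishes to infinite order at $J=0$ in both types of chart. The measure $dJ\,d\vartheta$ is a constant multiple of Lebesgue measure in $z$, so the density of $\mu_a$ is smooth and positive. Finally, $\rho_x$ is an orthogonal map in the chart $z$ and is affine in the collar coordinates.
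\end{proof}

\section{Main results}

A measure preserving map is \emph{Bernoulli} if it is measurably isomorphic to a Bernoulli shift. If $f\in\Diff^\infty_m(M)$ is ergodic, then
\[
\chi(f)=\lim_{n\to\infty}\frac1n\log\|Df^n_x\|
\]
exists and is constant almost everywhere, and the Lyapunov exponents of $f$ are $\pm\chi(f)$.

\begin{theorem}\label{main}
Let $M$ be a compact connected surface, orientable or not, with an area $m$. Let $\xi>0$.
\begin{enumerate}
\item Every connected component of $\Diff^\infty_m(M)$ contains a Bernoulli diffeomorphism $f$ with $\chi(f)=\xi$.
\item Suppose $M$ has no boundary. For every $m$-preserving homeomorphism $g$ of $M$ and every $\epsilon>0$, there is a Bernoulli diffeomorphism $f\in\Diff^\infty_m(M)$, isotopic to $g$, with $\chi(f)=\xi$ and $d(f,g)<\epsilon$.
\end{enumerate}
\end{theorem}

By Pesin's formula (see \cite{BP}), the metric entropy of $f$ equals $\chi(f)$. By Ornstein's theorem \cite{Orn}, entropy classifies Bernoulli shifts. This gives the following reformulation.

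\begin{corollary}
Every Bernoulli shift of finite positive entropy has a $C^\infty$ area preserving model in every isotopy class of every compact connected surface. On a closed surface, its smooth models are uniformly dense among area preserving homeomorphisms.
\end{corollary}

\begin{remark}
The uniform topology in statement (2) cannot be replaced by the $C^1$ topology, since $\chi(f)\le\log\sup_x\|Df_x\|$.
\end{remark}

\begin{remark}
Our method does not reach $\xi=0$, because all our maps have a strictly invariant cone field. The closely related problem of finding an ergodic zero entropy diffeomorphism of the disc with rational rotation number on the boundary is discussed in \cite[Section 1.2]{BKR}.
\end{remark}

\section{Dynamics near singularities}

We return to the family $f_a$ of Section \ref{models}. On the connected invariant open set $U=S\setminus\Sigma^*$, write tangent vectors as $v=(v_1,v_2)$ in flat charts. The form $Q(v)=v_1^2-v_2^2$ does not depend on the chart. Let $\Ks=\{Q\ge0\}$ be the corresponding cone field.

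\begin{lemma}\label{cones}
For every nonzero $v$ based in $U$ we have $Q(Df_av)>Q(v)$. If $v\in\Ks$ is based outside $N$, then $Q(Df_av)\ge\lambda^2Q(v)$. The system $(\widehat S,f_a,\mu_a)$ is Bernoulli.
\end{lemma}

\begin{proof}
Outside $N$ we have $Q(Df_av)=\lambda^2v_1^2-\lambda^{-2}v_2^2$, and both inequalities follow. Inside $N$, the maps $\rho_x$ preserve $Q$. The variational equations of $\Psi V$ are
\begin{equation}\label{var}
\begin{aligned}
\dot v_1&=L\big[(\Psi+s_1^2\Psi')v_1+s_1s_2\Psi'v_2\big],\\
\dot v_2&=-L\big[s_1s_2\Psi'v_1+(\Psi+s_2^2\Psi')v_2\big],
\end{aligned}
\end{equation}
where $\Psi'=d\Psi/dI\ge0$. Hence
\[
\frac d{dt}Q(v)=2L\big[\Psi\,(v_1^2+v_2^2)+\Psi'\,(s_1v_1+s_2v_2)^2\big]>0 .
\]
If $\widehat S$ is closed, Proposition \ref{KB} now gives the Bernoulli property. Otherwise we pass to the double of $\widehat S$. By Proposition \ref{smooth} and the formula for the density in its proof, the doubled map and the doubled area are smooth. We apply Proposition \ref{KB} to one copy of $U$.
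\end{proof}

Write $\chi(a)$ for the exponent of $(f_a,\mu_a)$. For $y\in U$ let
\[
E_a(y)=\bigcap_{n\ge0}Df_a^n\,\Ks(f_a^{-n}y).
\]
The derivative $Df_a$ maps $\Ks\setminus\{0\}$ into the interior of $\Ks$, so it does not expand the Hilbert projective metric of this cone. Outside $N$ it multiplies slopes by $\pm\lambda^{-2}$, so there it is a uniform contraction whose image has bounded diameter. Almost every backward orbit visits $S\setminus N$ infinitely often. Thus, for almost every $y$, the set $E_a(y)$ is a line in the interior of $\Ks$. For such $y$ put
\[
\ell_a(y)=\log\frac{|(Df_av)_1|}{|v_1|},\qquad 0\ne v\in E_a(y).
\]

\begin{lemma}\label{formula}
The functions $\ell_a$ are bounded, uniformly for $a$ in compact subsets of $(0,\infty)$, and
\[
\chi(a)=\int\ell_a\,d\mu_a\ \ge\ \frac{L}{4+2a}.
\]
\end{lemma}

\begin{proof}
Outside $N$ we have $\ell_a=L$. Inside $N$, the vector $DG_tv$ stays in $\Ks$, so $|v_2|\le|v_1|$ in \eqref{var}. Since $s_1^2+|s_1s_2|\le3I$, we obtain
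\begin{equation}\label{ellbound}
|\ell_a(y)|\le L\int_0^1(\Psi+3I\Psi')(G_ty)\,dt,\qquad y\in N .
\end{equation}
Here $I\Psi'=c_xI|w'|/(1+c_xw)^2$. For small $I$ we have $I|w'|\le w$, so $I\Psi'\le1$. For the other values of $I$, the quantity $I\Psi'$ is at most a constant times $c_x$. This proves the boundedness.

By the ergodic theorem, $\frac1n\log|(Df_a^nv)_1|\to\int\ell_a\,d\mu_a$ for almost every $y$ and nonzero $v\in E_a(y)$. If $k_n$ is the number of visits of the orbit to $S\setminus N$ before time $n$, then Lemma \ref{cones} gives
\[
(Df_a^nv)_1^2\ge Q(Df_a^nv)\ge\lambda^{2k_n}Q(v).
\]
Hence $\int\ell_a\,d\mu_a\ge L\,\mu_a(S\setminus N)\ge L/(4+2a)$.

Over a compact subset of $U$, the quantity $|v_1|$ is comparable on $\Ks$ to any Riemannian norm of $\widehat S$. Letting $n$ run through the return times to such a set, we see that $\int\ell_a\,d\mu_a$ is the Lyapunov exponent of $v$. It is positive, so it equals $\chi(a)$.
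\end{proof}

\begin{lemma}\label{continuity}
The function $\chi$ is continuous on $(0,\infty)$, and $\chi(a)\to0$ as $a\to\infty$.
\end{lemma}

\begin{proof}
Let $a_j\to a$, and let $y$ be a point at which $E_a(y)$ and all $E_{a_j}(y)$ are lines. The cones $Df_a^n\Ks(f_a^{-n}y)$ shrink to $E_a(y)$, and for fixed $n$ they depend continuously on $a$. Therefore $E_{a_j}(y)\to E_a(y)$ and $\ell_{a_j}(y)\to\ell_a(y)$. The functions $\ell_{a_j}q_{a_j}$ are dominated by a constant multiple of the integrable function $q_{\sup a_j}$. So $\chi(a_j)\to\chi(a)$.

For the limit, integrate \eqref{ellbound} against the $G_t$-invariant measure $\Psi^{-1}dI\,d\vartheta$. Since $G_t(N_x)\subset\{I<\lambda^4I_0\}$, we get
\[
(1+b+a)\,\chi(a)\le2L+3L\sum_{x\in\Sigma^*}p(x)\,\pi\int_0^{I_0}I\,\frac{\Psi'}{\Psi}\,dI ,
\]
where $p(x)\pi$ is the cone angle at $x$. Integration by parts gives
\[
\int_0^{I_0}I\,\frac{\Psi'}\Psi\,dI=\int_0^{I_0}\log(1+c_xw)\,dI\le I_0\log(1+c_x)+\int_0^{I_0}w\,dI .
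\]
Thus $\chi(a)=O(a^{-1}\log a)$ as $a\to\infty$.
\end{proof}

Lemmas \ref{formula} and \ref{continuity} and the intermediate value theorem give the following.

\begin{proposition}\label{tuning}
If $a_0>0$ and $0<\xi\le L/(4+2a_0)$, then $\chi(a)=\xi$ for some $a\ge a_0$. This holds for every admissible choice of $I_0$.
\end{proposition}

\section{Annular projections and flat cylinders}

In this section $S$ is orientable and $\Sigma$ is a fixed marked set. Let $\alpha$ be a curve. Let $\gamma,\gamma'$ be curves that cross $\alpha$, or invariant foliations of a pseudo-Anosov map. The \emph{annular projection distance} $d_\alpha(\gamma,\gamma')$ measures, up to a bounded error, how many times their lifts intersect in the annular cover of $S\setminus\Sigma$ associated with $\alpha$; see \cite[Section 2.4]{MM}. It is symmetric, satisfies the triangle inequality, and is invariant under homeomorphisms of $(S,\Sigma)$.

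A \emph{flat cylinder} is an embedded open Euclidean cylinder in $S\setminus\Sigma^*$. Its \emph{modulus} is its height divided by its circumference.

\begin{proposition}\label{annular}
There is a constant $K\ge1$, depending only on $(S,\Sigma)$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If the curves $\gamma,\gamma'$ cross $\alpha$ but do not cross each other, then $d_\alpha(\gamma,\gamma')\le K$.
\item Let $T$ be a product of one Dehn twist, in either direction, about each component of a multicurve containing $\alpha$. Then $d_\alpha(\gamma,T^k\gamma)\ge|k|-K$ for every curve $\gamma$ crossing $\alpha$.
\item If $\alpha,\beta,\gamma$ cross pairwise, then $\min\{d_\alpha(\beta,\gamma),d_\beta(\alpha,\gamma)\}\le K$.
\item For given curves $\gamma,\gamma'$, only finitely many isotopy classes $\alpha$ satisfy $d_\alpha(\gamma,\gamma')>K$.
\item Let $\phi$ be pseudo-Anosov and let $\alpha,\gamma$ be curves. For all large $n$, the curves $\phi^{\pm n}\gamma$ cross $\alpha$, and $d_\alpha(\phi^n\gamma,\Fs^u)\le K$ and $d_\alpha(\phi^{-n}\gamma,\Fs^s)\le K$.
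\item If $\phi$ is pseudo-Anosov and $d_\alpha(\Fs^u,\Fs^s)\ge K$, then $\alpha$ is isotopic to the core of a flat cylinder. For some $t\in\R$, this cylinder has modulus at least $d_\alpha(\Fs^u,\Fs^s)/K$ in the metric $e^{2t}ds_1^2+e^{-2t}ds_2^2$.
\end{enumerate}
\end{proposition}

For (a), (b) and (d) see \cite{MM}. Part (c) is Behrstock's inequality \cite{Beh}. Part (e) holds because every Hausdorff limit of the geodesics $\phi^n\gamma$ contains the attracting lamination of $\phi$. Part (f) is due to Rafi \cite{Rafi}; see also \cite[Section 5]{CRS}. We will use the following well-known consequence of (a) and (c).

\begin{lemma}\label{chain}
Let $\gamma_0,\dots,\gamma_n$ be curves such that consecutive ones cross and $d_{\gamma_i}(\gamma_{i-1},\gamma_{i+1})\ge\tau>2K$ for $0<i<n$. Then the curves cross pairwise, and $d_{\gamma_l}(\gamma_i,\gamma_j)\ge\tau-2K$ whenever $i<l<j$.
\end{lemma}

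\begin{proof}
We show by induction on $j-i\ge1$ that $\gamma_j$ crosses $\gamma_i$ and $d_{\gamma_i}(\gamma_{i+1},\gamma_j)\le K$. For $j=i+1$ this is (a). For $j>i+1$, the inductive hypothesis for the pair $(i+1,j)$ gives $d_{\gamma_{i+1}}(\gamma_i,\gamma_j)\ge\tau-K>K$. So $\gamma_i$ crosses $\gamma_j$ by (a), and $d_{\gamma_i}(\gamma_{i+1},\gamma_j)\le K$ by (c).

Reversing the order gives $d_{\gamma_l}(\gamma_{l-1},\gamma_i)\le K$ for $i<l$. The triangle inequality completes the proof.
\end{proof}

\section{Pseudo-Anosov approximation of area preserving homeomorphisms}

We again allow $S$ to be nonorientable. Give $S$ a smooth structure that agrees with that of $M$ away from $\Sigma_0$, and a Riemannian distance $d$. If $M$ is closed, we keep the original ones. The measure $m$ descends to $S$. It has full support and gives zero mass to points and smooth curves.

\begin{theorem}\label{approx}
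Let $g$ be an $m$-preserving homeomorphism of $(S,\Sigma_0)$. Let $\epsilon>0$ and $\Lambda>1$, and let $\Us$ be a weak$^*$ neighborhood of $m$. There are a finite set $P\subset S\setminus\Sigma_0$ and a homeomorphism $\phi$, pseudo-Anosov relative to $\Sigma=P\sqcup\Sigma_0$, such that:
\begin{enumerate}
\item $P$ is a single periodic orbit of $\phi$, and the uniform measure on $P$ belongs to $\Us$;
\item $\phi$ is isotopic to $g$ relative to $\Sigma_0$;
\item the dilatation of $\phi$ exceeds $\Lambda$;
\item $d(\phi,g)<\epsilon$.
\end{enumerate}
\end{theorem}

The proof occupies this section. Choose $0<\delta\le\eta$ such that $d(x,y)\le\delta$ implies $d(g(x),g(y))\le\eta$. Both numbers can be taken arbitrarily small. We require that:
\begin{itemize}
\item $13\eta<\epsilon$ and $100\eta<\operatorname{diam}S$;
\item a set of diameter less than $\delta$ has measure less than $1/4$ and contains at most one point of $\Sigma_0$.
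\end{itemize}
A further smallness condition on $\delta$, depending on $\Us$, appears in Lemma \ref{cycle}.

Take a very fine smooth triangulation of $S$. Shrink its dual cells slightly and round their corners to obtain disjoint closed discs, called \emph{$A$-discs}. Do the same with the triangles to obtain disjoint closed \emph{$B$-discs}. Let $A$ and $B$ be the two families of boundary circles, and let $\Gamma$ be their union. We arrange that $A$ and $B$ are transverse and that $\Gamma$ avoids $\Sigma_0$.

The components of $S\setminus\Gamma$ will be called \emph{cells}. They are open discs of four kinds: quadrilaterals, thin stars around the vertices, thin tripods inside the triangles, and small squares at the midpoints of the edges. Each circle of either family meets a circle of the other. The triangulation is taken so fine that all cells, $A$-discs and $B$-discs have diameter less than $\delta$, and every ball of radius $\delta$ contains two $A$-discs and two $B$-discs.

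\begin{lemma}\label{cycle}
If $\delta$ is small enough, there are a set $P\subset S\setminus(\Gamma\cup\Sigma_0)$ of prime cardinality $n>|\Sigma_0|$ and a homeomorphism $g_1$ of $S$ such that:
\begin{enumerate}[label=(\alph*)]
\item $g_1$ is isotopic to $g$ relative to $\Sigma_0$, permutes $P$ cyclically, and satisfies $d(g_1,g)\le6\eta$;
\item every cell contains at least one and fewer than $n/2$ points of $P$, and the uniform measure on $P$ lies in $\Us$;
\item relative to $\Sigma=P\sqcup\Sigma_0$, every curve of $A$ crosses some curve of $g_1(B)$, and every curve of $g_1(B)$ crosses some curve of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form a directed graph on the set of cells, with an edge $R\to R'$ whenever $\operatorname{dist}(g(R),R')<2\eta$. Let $W$ be the union of a nonempty proper set of cells. The closure of the union of their successors contains the $\eta$-neighborhood of $g(\overline W)$. Since $S$ is connected and $m$ has full support, this neighborhood has measure strictly greater than $m(W)$. So the iterated successors of any cell eventually comprise all cells. In other words, the adjacency matrix is primitive.

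The weights $m(R\cap g^{-1}R')$ vanish off the edges, and both the incoming and the outgoing weights at $R$ add up to $m(R)$. They are therefore a nonnegative combination of cycles of the graph. Traverse each of these cycles a number of times proportional to its coefficient, include one fixed path that uses every edge, and join the pieces by paths of bounded length. By primitivity, for every large $n$ this produces a closed path $R_0\to\dots\to R_{n-1}\to R_0$ of length exactly $n$. It uses every edge and visits each cell $R$ with frequency $m(R)+O(1/n)$.

Take $n$ to be a large prime, choose distinct points $p_i\in R_i\setminus\Sigma_0$, and let $P=\{p_i:i\in\Z/n\Z\}$. Then (b) holds if $\delta$ is small and $n$ is large.

We have $d(g(p_i),p_{i+1})<4\eta$. Join $g(p_i)$ to $p_{i+1}$ by a smooth path, parametrized by $[0,1]$, of speed less than $5\eta$. After a small perturbation fixing the endpoints, these paths avoid $\Sigma_0$ and occupy distinct positions at each time. Their velocities extend to a time-dependent vector field of norm at most $6\eta$ that vanishes near $\Sigma_0$. Let $\kappa$ be its time-one map. Then $g_1=\kappa\circ g$ satisfies (a).

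For a $B$-disc $D'$ and an $A$-disc $D$, write $D'\to D$ if some edge leads from a cell in $D'$ to a cell in $D$. Every $\delta$-ball contains two discs of each family. Hence each $D'$ leads to at least two $A$-discs, and each $D$ is reached from at least two $B$-discs.

Suppose $D'\to D$, and put $X=P\cap g_1(D')$ and $Y=P\cap D$. Our closed path uses every edge, so $X\cap Y$, $X\setminus Y$ and $Y\setminus X$ are all nonempty. The set $P\setminus(X\cup Y)$ is nonempty too, because $X\cup Y$ has diameter less than $20\eta$ and every cell meets $P$. Two disjoint separating curves cannot divide $P$ into four nonempty parts. So $g_1(\partial D')$ crosses $\partial D$, which proves (c).
\end{proof}

From now on, curves are taken relative to $\Sigma$. Since every cell contains a marked point, $A$ and $B$ are multicurves with no curve in common up to isotopy, and they form no bigon without marked points. They are therefore in minimal position. We will use the standard fact that this position is unique up to ambient isotopy relative to $\Sigma$; see \cite[Lemma 2.9]{FM} and \cite{Ep}.

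Let $T_A$ be a product of one Dehn twist about each curve of $A$. We take the twists supported in disjoint annuli that avoid $\Sigma$ and have diameter less than $\delta$. Define $T_B$ in the same way. For a large integer $k$, put
\[
\psi=T_A^k\circ g_1\circ T_B^k .
\]
Each twisting curve bounds a disc containing at most one point of $\Sigma_0$. Hence $\psi$ is isotopic to $g$ relative to $\Sigma_0$. Moreover $\psi=g_1$ on $\Sigma$, and for every $k$,
\begin{equation}\label{psiclose}
d(\psi,g)\le8\eta .
\end{equation}

Define multicurves $Z_j$, $j\in\Z$, by $Z_0=A$, $Z_1=B$ and $Z_{j+2}=\psi^{-1}(Z_j)$. Up to isotopy,
\[
Z_{-1}=T_A^kg_1(B),\qquad Z_2=T_B^{-k}g_1^{-1}(A).
\]
By Lemma \ref{cycle}(c), each curve of $Z_j$ crosses a curve of $Z_{j-1}$ and a curve of $Z_{j+1}$. Thus each curve of $Z_j$ belongs to a \emph{chain}, by which we mean a sequence $(z_i)_{i\in\Z}$ of curves $z_i\in Z_i$ in which consecutive curves cross.

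If $S$ is nonorientable, we apply the results of Section 6 on the orientation double cover. We then replace $\Sigma$ by its preimage, curves by the components of their preimages, and maps by lifts, without changing notation. The twists lift to products of twists. The crossing properties just stated persist, because hyperbolic geodesic representatives lift.

By Proposition \ref{annular}(b) and the triangle inequality, there is a constant $K_1$, independent of $k$, such that every chain satisfies
\begin{equation}\label{twist}
d_{z_j}(z_{j-1},z_{j+1})\ge\tau:=k-K_1\qquad\text{for all }j .
\end{equation}
Indeed, for $j=0,1$ this follows from the formulas for $Z_{-1}$ and $Z_2$, since the finite families $A$, $B$, $g_1(B)$ and $g_1^{-1}(A)$ do not depend on $k$. The other cases follow by applying powers of $\psi$. We assume $\tau\ge8K$.

\begin{lemma}\label{ispA}
The map $\psi$ is isotopic relative to $\Sigma$ to a pseudo-Anosov homeomorphism $\phi$.
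\end{lemma}

\begin{proof}
We first show that a curve $\gamma$ whose isotopy class is fixed by some iterate $\psi^r$, $r\ge1$, cannot cross a curve of $A\cup B$. Suppose $\gamma$ crosses the member $z_j$ of a chain. By \eqref{twist}, either $d_{z_j}(\gamma,z_{j+1})\ge\tau/2$ or $d_{z_j}(\gamma,z_{j-1})\ge\tau/2$. The two cases are symmetric, so assume the first.

For any $l>j$, Lemma \ref{chain} applies to $\gamma,z_j,\dots,z_l$ with constant $\tau/2$. It shows that $z_j,\dots,z_{l-1}$ are $l-j$ distinct curves $\alpha$ with $d_\alpha(\gamma,z_l)\ge2K$. A suitable power of $\psi^r$ fixes $\gamma$ and sends $z_l$ into the finite family $Z_0\cup\dots\cup Z_{2r-1}$. As $l\to\infty$, this contradicts Proposition \ref{annular}(d). The claim also holds on a nonorientable $S$, since a periodic curve lifts to periodic curves.

Curves of $A$ cross curves of $B$, so the class of $\psi$ has infinite order. Suppose it preserves a multicurve in $S$. By the claim, and by passing to hyperbolic geodesic representatives, we can isotope this multicurve off $\Gamma$. Each component then lies in a cell and bounds a disc there. This disc contains at least two marked points, hence at least one point of $P$, and it contains fewer than half of the points of $P$.

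Consider the maximal discs among these. They are disjoint. The sets of marked points that they contain are permuted by $\psi$, because the disc is the side of its boundary that contains fewer points of $P$. Since $\psi$ acts on $P$ as a cycle of prime length $n$, there are exactly $n$ maximal discs, each with one point of $P$. Each must then also contain a point of $\Sigma_0$, contrary to $n>|\Sigma_0|$. Proposition \ref{NT} finishes the proof.
\end{proof}

A \emph{regular geodesic} is a simple closed geodesic of the flat metric of $\phi$ that avoids $\Sigma^*$. The map $\phi$ sends regular geodesics to regular geodesics. Away from $\Sigma$ all cone angles are at least $2\pi$. So, by the Gauss--Bonnet formula, two regular geodesics cannot bound a bigon without marked points. They are therefore in minimal position. In particular, two nonisotopic regular geodesics that do not cross are disjoint.

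\begin{lemma}\label{cylinders}
If $k$ is large, then $\lambda>\Lambda$, and $\phi$ can be chosen in its isotopy class so that all curves of $A\cup B$ are regular geodesics.
\end{lemma}

\begin{proof}
Let $\alpha\in A\cup B$ and include it in a chain. By Lemma \ref{chain}, $d_\alpha(z_{-l},z_l)\ge\tau-2K$ for all $l\ge2$. The curves $z_{-l}$ and $z_l$ are images of curves of $A\cup B$ under large positive and negative powers of $\psi$, respectively. Proposition \ref{annular}(e) therefore gives
\[
d_\alpha(\Fs^u,\Fs^s)\ge\tau-4K .
\]
By Proposition \ref{annular}(f), $\alpha$ is isotopic to the core of a flat cylinder. After a rescaling of the flat coordinates, which does not change the form of $\phi$, this cylinder has modulus at least $(\tau-4K)/K$.

Let $r$ be the maximal number of curves in a multicurve, and suppose $\lambda\le\Lambda$. The map $\phi$ changes moduli by a factor of at most $\lambda^2$. So for large $k$ the cylinders of $\alpha,\phi(\alpha),\dots,\phi^r(\alpha)$ all have modulus greater than $1$. If the cores of two flat cylinders cross, then the circumference of each is at least the height of the other, so the product of their moduli is at most $1$. Hence these $r+1$ curves do not cross one another, and two of them must be isotopic. This contradicts Proposition \ref{NT}, so $\lambda>\Lambda$.

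We have shown that the curves of $A\cup B$ are isotopic to regular geodesics. This is also true on a nonorientable $S$. Indeed, the two lifts of such a curve are nonisotopic and do not cross. A core of one and its image under the deck transformation are thus disjoint, and they project to a regular geodesic.

The geodesic representatives of $A$ and $B$ are in minimal position. So some homeomorphism isotopic to the identity relative to $\Sigma$ carries them onto $A$ and $B$. We conjugate $\phi$, together with its flat charts, by this homeomorphism.
\end{proof}

The map $\phi$ now has properties (1)--(3) of Theorem \ref{approx}. The next lemma gives (4) and completes the proof of that theorem.

\begin{lemma}
We have $d(\phi,g)\le13\eta$.
\end{lemma}

\begin{proof}
Let $x\in S$, and let $R$ be a cell with $x\in\overline R$. Let $O$ be the closed ball of radius $10\eta$ about $g(x)$. For $\beta\in A\cup B$, write $D_\beta$ for the corresponding $A$-disc or $B$-disc, and call $\beta$ \emph{far} if $D_\beta\cap O=\emptyset$.

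If $\alpha\in A\cup B$ meets $\overline R$, then $D_\alpha$ lies within $2\delta$ of $x$, so $\psi(D_\alpha)\subset O$ by \eqref{psiclose}. Since $\phi=\psi$ on $\Sigma$, we also have
\begin{equation}\label{marks}
\emptyset\ne\phi(R)\cap P=\psi(R\cap P)\subset O .
\end{equation}

Let $\beta$ be far and let $\alpha$ meet $\overline R$. Then $\psi(\alpha)$ is disjoint from $\beta$. The two curves are not isotopic, because they divide $P$ differently. The regular geodesic $\phi(\alpha)$ is isotopic to $\psi(\alpha)$, so it is disjoint from the regular geodesic $\beta$. It follows that $\beta$ misses $\phi(\partial R)$.

If $\beta$ met $\phi(R)$, it would therefore lie in this open disc and would bound a disc inside it. One of the two components of $S\setminus\beta$ would then be contained in $\phi(R)$. But both components contain points of $P$ outside $O$, contrary to \eqref{marks}. Thus the connected set $\phi(\overline R)$ meets $O$ and misses every far curve.

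Suppose $\phi(\overline R)$ contains a point at distance more than $13\eta$ from $g(x)$. By connectedness it contains a point $y$ at distance exactly $13\eta$. Let $R'$ be a cell with $y\in\overline{R'}$. The discs of all curves meeting $\overline{R'}$ lie within $2\delta$ of $y$, so these curves are far. Hence $\phi(\overline R)$ misses $\partial R'$, and so $\phi(\overline R)\subset R'$. This is impossible, because $R'$ is disjoint from $O$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We begin with statement (2), so that $S=M$ and $\Sigma_0=\emptyset$. Choose $\epsilon_1\in(0,\epsilon/3)$ such that $d(x,y)<\epsilon_1$ implies $d(g(x),g(y))<\epsilon/3$. Let $\Us$ be an open neighborhood of $m$ given by Lemma \ref{moser} for $\epsilon_1$. Choose an open neighborhood $\Us'$ of $m$ and a number $a_0>0$ such that every probability measure within total variation distance $4/a_0$ of $\Us'$ lies in $\Us$. This is possible because a basic weak$^*$ neighborhood involves only finitely many continuous functions.

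Apply Theorem \ref{approx} with $\epsilon/3$, $\Us'$ and $\Lambda=e^{(4+2a_0)\xi}$. We obtain $P$ and $\phi$, and we form the family $f_a$ of Section \ref{models}. As $I_0\to0$, the measure $\nu$ tends to the uniform measure on $P$, and $f_a$ tends to $\phi$ uniformly on $S$ and uniformly in $a$. Fix $I_0$ so small that $\nu\in\Us'$ and $d(f_a,g)<\epsilon/3$ for all $a$.

Since $L>(4+2a_0)\xi$, Proposition \ref{tuning} gives $a\ge a_0$ with $\chi(a)=\xi$. The system $(\widehat S,f_a,\mu_a)$ is smooth by Proposition \ref{smooth} and Bernoulli by Lemma \ref{cones}. By \eqref{mua}, $\mu_a\in\Us$.

The identity map $\widehat S\to M$ is a homeomorphism. By Proposition \ref{standard}(a), there is a diffeomorphism $h\colon\widehat S\to M$ isotopic to it and so close to it that
\[
h_*\mu_a\in\Us\qquad\text{and}\qquad d(hf_ah^{-1},g)<\epsilon/3 .
\]
Lemma \ref{moser} gives a diffeomorphism $u$ of $M$, isotopic to the identity, with $u_*h_*\mu_a=m$ and $d(u,\id)<\epsilon_1$. Put
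\[
f=u\circ h\circ f_a\circ h^{-1}\circ u^{-1}.
\]
Then $f\in\Diff^\infty_m(M)$ is Bernoulli, is isotopic to $g$, and has $\chi(f)=\xi$. Finally,
\[
d(f,g)\le d(u,\id)+d(hf_ah^{-1},g)+d(gu^{-1},g)<\epsilon .
\]
This proves statement (2).

For statement (1), let $M$ be arbitrary and let $g$ belong to the given component of $\Diff^\infty_m(M)$. It induces an $m$-preserving homeomorphism of $(S,\Sigma_0)$. Apply Theorem \ref{approx} to this homeomorphism, with $\Lambda=e^{6\xi}$ and any $\epsilon$ and $\Us$. Proposition \ref{tuning} with $a_0=1$ gives a smooth Bernoulli system $(\widehat S,f_a,\mu_a)$ with exponent $\xi$. On $S$, the map $f_a$ is isotopic to $g$ relative to $\Sigma_0$.

Both $\widehat S$ and $M$ collapse to $(S,\Sigma_0)$. By Proposition \ref{standard}(b), there is a diffeomorphism $h\colon\widehat S\to M$ that induces the trivial isotopy class of this pair. By Proposition \ref{standard}(c), we may assume $h_*\mu_a=m$. Then $f=hf_ah^{-1}$ is a Bernoulli element of $\Diff^\infty_m(M)$ with $\chi(f)=\xi$. It is isotopic to $g$ by Proposition \ref{standard}(b), and it lies in the component of $g$ by Proposition \ref{standard}(d). \qed

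\begin{thebibliography}{99}

\bibitem{Ban} A. Banyaga. Formes-volume sur les vari\'et\'es \`a bord. \emph{Enseign. Math.} 20 (1974), 127--131.

\bibitem{BP} L. Barreira and Ya. Pesin. \emph{Nonuniform Hyperbolicity}. Cambridge University Press, 2007.

\bibitem{Beh} J. Behrstock. Asymptotic geometry of the mapping class group and Teichm\"uller space. \emph{Geom. Topol.} 10 (2006), 1523--1578.

\bibitem{BKR} J. Bochi, A. Katok and F. Rodriguez Hertz. Flexibility of Lyapunov exponents. \emph{Ergod. Th. \& Dynam. Sys.} 42 (2022), 554--591; arXiv:1908.07891.

\bibitem{Boy} P. Boyland. Topological methods in surface dynamics. \emph{Topology Appl.} 58 (1994), 223--298.

\bibitem{CRS} Y.-E. Choi, K. Rafi and C. Series. Lines of minima and Teichm\"uller geodesics. \emph{Geom. Funct. Anal.} 18 (2008), 698--754.

\bibitem{CLM} M. Clay, C. Leininger and J. Mangahas. The geometry of right-angled Artin subgroups of mapping class groups. \emph{Groups Geom. Dyn.} 6 (2012), 249--278.

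\bibitem{DP} D. Dolgopyat and Ya. Pesin. Every compact manifold carries a completely hyperbolic diffeomorphism. \emph{Ergod. Th. \& Dynam. Sys.} 22 (2002), 409--435.

\bibitem{Ep} D. B. A. Epstein. Curves on 2-manifolds and isotopies. \emph{Acta Math.} 115 (1966), 83--107.

\bibitem{FM} B. Farb and D. Margalit. \emph{A Primer on Mapping Class Groups}. Princeton University Press, 2012.

\bibitem{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru. \emph{Travaux de Thurston sur les surfaces}. Ast\'erisque 66--67, 1979.

\bibitem{GK} M. Gerber and A. Katok. Smooth models of Thurston's pseudo-Anosov maps. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 15 (1982), 173--204.

\bibitem{HJJ} H. Hu, M. Jiang and Y. Jiang. Infimum of the metric entropy of volume preserving Anosov systems. \emph{Discrete Contin. Dyn. Syst.} 37 (2017), 4767--4783.

\bibitem{K79} A. Katok. Bernoulli diffeomorphisms on surfaces. \emph{Ann. of Math.} 110 (1979), 529--547.

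\bibitem{KB} A. Katok, with the collaboration of K. Burns. Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems. \emph{Ergod. Th. \& Dynam. Sys.} 14 (1994), 757--785.

\bibitem{Lax} P. Lax. Approximation of measure preserving transformations. \emph{Comm. Pure Appl. Math.} 24 (1971), 133--135.

\bibitem{MM} H. Masur and Y. Minsky. Geometry of the complex of curves II: Hierarchical structure. \emph{Geom. Funct. Anal.} 10 (2000), 902--974.

\bibitem{Mos} J. Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120 (1965), 286--294.

\bibitem{Mun} J. Munkres. Obstructions to the smoothing of piecewise-differentiable homeomorphisms. \emph{Ann. of Math.} 72 (1960), 521--554.

\bibitem{Orn} D. Ornstein. Bernoulli shifts with the same entropy are isomorphic. \emph{Adv. Math.} 4 (1970), 337--352.

\bibitem{OU} J. Oxtoby and S. Ulam. Measure-preserving homeomorphisms and metrical transitivity. \emph{Ann. of Math.} 42 (1941), 874--920.

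\bibitem{Pen} R. Penner. A construction of pseudo-Anosov homeomorphisms. \emph{Trans. Amer. Math. Soc.} 310 (1988), 179--197.

\bibitem{PSS} Ya. Pesin, S. Senti and F. Shahidi. Area preserving surface diffeomorphisms with polynomial decay of correlations are ubiquitous. arXiv:2003.08503.

\bibitem{Rafi} K. Rafi. A characterization of short curves of a Teichm\"uller geodesic. \emph{Geom. Topol.} 9 (2005), 179--202.

\bibitem{Th} W. Thurston. On the geometry and dynamics of diffeomorphisms of surfaces. \emph{Bull. Amer. Math. Soc.} 19 (1988), 417--431.

\bibitem{V} D. Veconi. Thermodynamics of smooth models of pseudo-Anosov homeomorphisms. \emph{Ergod. Th. \& Dynam. Sys.} 42 (2022); arXiv:1912.09625.

\bibitem{Wu} Y. Wu. Canonical reducing curves of surface homeomorphism. \emph{Acta Math. Sinica (N.S.)} 3 (1987), 305--313.

\end{thebibliography}

\end{document}
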